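\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}\def\W{\mathbb W}
\def\HH{\mathbb H}\def\K{\mathbb K}\def\d{{\rm d}}\def\e{{\rm e}}
\def\F{\mathscr F}\def\G{\mathscr G}\def\PP{\mathscr P}\def\L{\mathscr L}
\def\B{\mathcal B}\def\bH{\mathbf H}\def\bA{\mathbf A}
\def\<{\langle}\def\>{\rangle}\def\nn{\nabla}\def\pp{\partial}
\def\kk{\kappa}\def\vv{\varepsilon}\def\si{\sigma}\def\tW{\tilde W}\def\tP{\tilde\P}

\title{\bf Uniqueness and Bismut Formula for Mean Field Games with Common Noise and without Monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\allowdisplaybreaks
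\maketitle

\begin{abstract}
A Girsanov transform of the common noise is combined with a Sobolev estimate for stochastic Hamilton--Jacobi--Bellman equations to prove that an arbitrarily small common noise restores uniqueness for second order mean field games, in every dimension and on every time horizon. No monotonicity is assumed, and the costs may be merely measurable in the distribution variable. For costs regular in this variable, a Bismut formula holds for the Lions derivative along the equilibrium, and closed-loop Nash equilibria of the $N$-player games converge at a polynomial rate.
\end{abstract}

\section{Introduction}

Distribution dependent SDEs (DDSDEs), or McKean--Vlasov SDEs, describe a typical member of a large interacting population. Their regularity in the initial distribution is measured by the Lions derivative. A Bismut formula for this derivative was obtained in \cite{RW} for regular coefficients, and by Huang, Song and Wang \cite{HSW} for drifts that are only Dini continuous in space; see \cite{R26,MR} for recent formulas with singular interactions or distribution dependent noise. In these works the drift is prescribed, and its regularity in the distribution is a hypothesis.

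The Lions derivative was introduced for mean field games \cite{LL,HMC,CD}, where the drift is an unknown: it is the best response of a player to the population. The equilibrium is unique and smooth in the initial distribution on short horizons, and under monotonicity conditions \cite{CDLL,GMMZ}. Otherwise there may be several equilibria \cite{BF}, and then there is nothing to differentiate.

A long-standing question is whether a common noise can restore uniqueness. Positive answers are known for linear-quadratic games \cite{FT}, for finite state spaces \cite{BCCD}, and for a randomized model whose players carry an extra label and interact locally in it \cite{D19}. Delarue and Ouknine \cite{DO} treated first order games on the real line, using the rearranged stochastic heat equation of \cite{DH}, which is a one-dimensional construction. For regularization of uncontrolled DDSDEs by common noise see \cite{M,CJ}. As far as we know, the question has remained open for general games on a continuous state space of dimension $d\ge2$.

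In this paper we answer it for second order games in all dimensions, and we extend the Bismut formula to the resulting equilibria. The noise is a Gaussian velocity field that transports all players and does not depend on the population.

Let $\PP_2$ be the space of probability measures on $\R^d$ with finite second moment, let $\W_1$ be the $L^1$-Wasserstein distance, and write $\HH^r=W^{r,2}(\R^d)$. Fix $T,\kk,\vv>0$ and an integer $s>\frac d2+2$. Let $\K$ be the space of $\HH^s$ vector fields with the norm
$$\|h\|_\K^2=\vv^{-2}\int(1+|k|^2)^s|\hat h(k)|^2\d k .$$
Throughout, Lebesgue measure in Fourier variables includes the factor $(2\pi)^{-d}$. Take an orthonormal basis $(\si_n)$ of $\K$, and identify $h=\sum_nh^n\si_n$ with $(h^n)\in\ell^2$. Since $\K$ is a reproducing kernel space embedded in $C_b^2$, the map $\si=(\si_n)$ is $C_b^2$ with values in $\ell^2$, and
$$\sum_n\si_n(x)\si_n(x)^*=qI,\qquad q:=\vv^2\int(1+|k|^2)^{-s}\d k.$$
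For a sequence $W=(W^n)$ of independent Brownian motions, write $\si(x)\d W=\sum_n\si_n(x)\d W^n$. A player with control $\alpha$ moves according to
\begin{equation}\label{X}
\d X_t=\alpha_t\d t+\sqrt{2\kk}\,\d B_t+\si(X_t)\d W_t,\quad t\in[0,T],
\end{equation}
and, facing a random flow $(\mu_t)$ in $\PP_2$, pays
$$J(\alpha)=\E\Big[\int_0^TL_t(X_t,\alpha_t,\mu_t)\d t+g(X_T,\mu_T)\Big].$$
Here $L_t(x,a,\mu)=\sup_p\{-\<a,p\>-H_t(x,p,\mu)\}$ for a Hamiltonian $H$.

\begin{defn}\label{D1}
An \emph{equilibrium} with initial distribution $\mu\in\PP_2$ is a collection $(X,\alpha,B,W,(\mu_t))$ on a probability space with filtrations $\G_t\subset\F_t$, satisfying the usual conditions, such that:
\begin{enumerate}
\item[(a)] $\G$-martingales are $\F$-martingales, $W$ is a $\G$-Brownian motion, $B$ is an $\F$-Brownian motion on $\R^d$, $X_0$ is $\F_0$-measurable with law $\mu$, and $(X_0,B)$ is independent of $\G_T$;
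\item[(b)] $(\mu_t)$ is continuous and $\G$-adapted, $X$ solves \eqref{X}, and $\alpha$ minimizes $J$ among $\F$-progressive controls with $\E\int_0^T|\alpha_t|\d t<\infty$;
\item[(c)] $\mu_t=\L(X_t|\G_T)$ for $t\in[0,T]$.
\end{enumerate}
It is called \emph{strong} if $(\mu_t)$ is adapted to $W$.
\end{defn}

The common information $\G$ may be larger than that generated by $W$, so the definition allows weak equilibria in the spirit of \cite{CDL}.

\begin{defn}
A function $F$ on $\PP_2$, with values in a Hilbert space, is \emph{$L$-differentiable} at $\mu$ if there is a bounded linear map $\phi\mapsto D^L_\phi F(\mu)$ on $L^2(\R^d\to\R^d;\mu)$ such that
$$F(\mu\circ({\rm Id}+\phi)^{-1})=F(\mu)+D^L_\phi F(\mu)+o(\|\phi\|_{L^2(\mu)}).$$
The norm of this map is denoted by $\|D^LF(\mu)\|$.
\end{defn}

Section 2 contains the main result and Section 3 its proof.

\section{The main result}

Our basic assumption requires no continuity in the distribution variable.

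\begin{enumerate}
\item[{\bf (H)}] $H$ and $g$ are measurable, and $H$ is convex and differentiable in $p$. The function $\pp_pH$ is $C^{s+2}$ in $(x,p)$, and for each $R>0$ its derivatives of order $0,\dots,s+2$ are bounded on $\{|p|\le R\}$, uniformly in $(t,x,\mu)$. Moreover, $|\nn_xH_t(x,p,\mu)|\le K(1+|p|)$ for a constant $K$, and
$$\sup_{t,\mu}\big\{\|H_t(\cdot,0,\mu)\|_{\HH^s}+\|\pp_pH_t(\cdot,0,\mu)\|_{\HH^s}+\|g(\cdot,\mu)\|_{\HH^{s+1}}\big\}<\infty.$$
\end{enumerate}
For $u\in\HH^{s+1}$ put
$$\bH_t(u,\mu)=H_t(\cdot,\nn u,\mu),\qquad \bA_t(u,\mu)=-\pp_pH_t(\cdot,\nn u,\mu),\qquad g(\mu)=g(\cdot,\mu).$$
By the product and composition estimates of Moser \cite[Ch.~13, \S3]{T}, the maps $\bH_t(\cdot,\mu)$ and $\bA_t(\cdot,\mu)$ are bounded and Lipschitz from balls of $\HH^{s+1}$ into $\HH^s$ and $\K$ respectively, uniformly in $(t,\mu)$, and
\begin{equation}\label{tame}
\|\bH_t(u,\mu)\|_{\HH^s}\le C_\ell(1+\|u\|_{\HH^{s+1}})\quad\text{if }\|\nn u\|_\infty\le\ell .
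\end{equation}

In the next two conditions, $G$ is each of $\bH_t,\bA_t,g$, with the norm of $\HH^s,\K,\HH^{s+1}$ respectively. The bounds are uniform in $t$, in the measures, and for $u,u'$ in any given ball of $\HH^{s+1}$.
\begin{enumerate}
\item[{\bf (L)}] $\|G(u,\mu)-G(u,\nu)\|\le K\W_1(\mu,\nu)$.
\item[{\bf (C)}] There are bounded linear maps $G_u(u,\mu)$ and functions $y\mapsto G_\mu(u,\mu)(y)$, measurable in all variables, such that $D^LG:=\nn_yG_\mu$ is bounded and Lipschitz in $y$, and
\begin{align*}
&\Big\|G(u',\nu)-G(u,\mu)-G_u(u,\mu)(u'-u)-\int G_\mu(u,\mu)\,\d(\nu-\mu)\Big\|\\
&\qquad\le K\big(\|u'-u\|_{\HH^{s+1}}^2+\W_1(\mu,\nu)^2\big).
\end{align*}
\end{enumerate}
Since $G$ is bounded on balls, {\bf (C)} implies {\bf (L)}.

\begin{exa}\label{EX}
Let $L=\frac12|a-b_0(x,\mu)|^2+F(x,\mu)$, so that $H=\frac12|p|^2-\<b_0,p\>-F$. Then {\bf (H)} holds if $b_0,F,g$ are measurable in $\mu$ and bounded in $\HH^s\cap C_b^{s+2}$, $\HH^s$, $\HH^{s+1}$ respectively. Condition {\bf (C)} holds too if they have the form $\int\mathcal K(\cdot,y)\mu(\d y)$, with $y\mapsto\mathcal K(\cdot,y)$ of class $C_b^2$ in these spaces. This covers convolution with Schwartz functions of any sign and size.

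Uniqueness fails in this class without common noise. Take $b_0=0$, $F=0$, $X_0=0$ and $g(x,\mu)=-\beta\psi(x)\mu(\psi)$, with $0\ne\psi\in C_0^\infty$ odd. If $\si=0$ and $\mu_T(\psi)=z$, the optimal $X_T$ has density proportional to $\e^{\beta z\psi/(2\kk)}$ with respect to $N(0,2\kk TI)$. The mean of $\psi$ under this law is a bounded, odd, smooth function of $z$, whose slope at $0$ exceeds $1$ for large $\beta$. So there are at least three equilibria.
\end{exa}

We also consider the game with $N$ players, in closed-loop form. Take independent $W$, Brownian motions $\bar B^1,\dots,\bar B^N$, and $X_0^1,\dots,X_0^N$ with law $\mu$. Let
$$\d X^i_t=\sqrt{2\kk}\,\d\bar B^i_t+\si(X^i_t)\d W_t,\qquad m^N_t=\frac1N\sum_i\delta_{X^i_t}.$$
A \emph{strategy} is a process bounded by a given $\rho>0$ and progressive for the completed filtration of $(X^1,\dots,X^N,W)$. For a profile $\boldsymbol\alpha=(\alpha^i)$, let $\P^{\boldsymbol\alpha}$ be the Girsanov measure under which $W$ and $B^i:=\bar B^i-(2\kk)^{-1/2}\int_0^\cdot\alpha^i_t\d t$ are independent Brownian motions. Then $X^i$ solves \eqref{X} with $(\alpha^i,B^i)$. Player $i$ pays
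$$J^i(\boldsymbol\alpha)=\E^{\boldsymbol\alpha}\Big[\int_0^TL_t(X^i_t,\alpha^i_t,m^N_t)\d t+g(X^i_T,m^N_T)\Big].$$
The profile is a \emph{$\delta$-Nash equilibrium} if $J^i(\boldsymbol\alpha)\le J^i(\beta,\boldsymbol\alpha^{-i})+\delta$ for every $i$ and every strategy $\beta$.

\begin{thm}\label{T}
Assume {\bf (H)}. For any $d\ge1$ and $T,\kk,\vv>0$, the following statements hold.
\begin{enumerate}
\item[$(1)$] For every $\mu\in\PP_2$ an equilibrium exists, and all equilibria give the same law to $(X,B,W,(\mu_t))$. The optimal control is $\alpha_t=A_t(X_t)$ for a bounded $\G$-progressive process $A$ in $\K$.

\item[$(2)$] Assume also {\bf (L)}. There is a bounded map $U:[0,T]\times\PP_2\to\HH^{s+1}$ with
$$\|U_t(\mu)-U_t(\nu)\|_{\HH^{s+1}}\le C\W_1(\mu,\nu),$$
such that the minimal cost is $\int U_0(\mu)\d\mu$ and every equilibrium solves the DDSDE
\begin{equation}\label{DD}
\d X_t=b_t(X_t,\mu_t)\d t+\sqrt{2\kk}\,\d B_t+\si(X_t)\d W_t,
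\end{equation}
where $b_t(\cdot,\mu):=\bA_t(U_t(\mu),\mu)$. Every equilibrium is strong and is determined pathwise by $(X_0,B,W)$.

\item[$(3)$] Assume also {\bf (C)}. Let $f$ be bounded and measurable, and put $P_tf(\mu)=\E f(X_t)$ for the equilibrium starting from $\mu$. Then $U_t$ and $P_tf$ are $L$-differentiable for $t\in(0,T]$, as is $U_0$, and
\begin{equation}\label{BIS}
D^L_\phi P_tf(\mu)=\E\Big[f(X_t)\Big(\frac1{t\sqrt{2\kk}}\int_0^t\<V_r,\d B_r\>+\int_0^t\<\dot A_r,\d W_r\>\Big)\Big].
\end{equation}
Here $V_0=\phi(X_0)$, $\d V_r=\nn_{V_r}A_r(X_r)\d r+\nn_{V_r}\si(X_r)\d W_r$, and $\dot A$ is the $\K$-valued process given by the linear equation \eqref{LIN} below. Consequently,
\begin{equation}\label{GR}
\|D^LP_tf(\mu)\|\le\frac C{\sqrt t}\big\{P_tf^2(\mu)-(P_tf(\mu))^2\big\}^{\frac12}.
\end{equation}

\item[$(4)$] Assume also {\bf (L)}. There are $\rho_0>0$ and $\gamma=\gamma(d)>0$ with the following property. For $\rho\ge\rho_0$ and $\mu\in\PP_2$ there is $C>0$ such that, for all $N\ge1$ and $\delta\in[0,1]$, every $\delta$-Nash equilibrium $\boldsymbol\alpha$ satisfies
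$$\frac1N\sum_{i=1}^N\E^{\boldsymbol\alpha}\sup_{t\le T}|X^i_t-X^{*,i}_t|^2\le C\Big(\delta+\frac1N\Big)^\gamma,$$
where $X^{*,i}$ solves \eqref{DD} with data $(X_0^i,B^i,W)$.
\end{enumerate}
\end{thm}

\paragraph{Remark 2.1.} Absorbing the equilibrium drift into the common noise by Girsanov's theorem is an idea from \cite{FT,D19}. For uncontrolled one-dimensional equations it is used in \cite{M}, with a noise of the present type. It requires the drift to lie in the Cameron--Martin space $\K$. As an $\ell^2$-valued function, however, $\si$ has only about $s-\frac d2$ derivatives. Estimates for backward SPDEs based on the smoothness of $\si$ therefore lose $\frac d2$ derivatives. The new point is Lemma \ref{KEY}, which avoids this loss and keeps the parabolicity constant.

\paragraph{Remark 2.2.} In \cite{CDLL}, convergence of Nash equilibria with a rate is derived from a classical solution of the master equation, under monotonicity. Without monotonicity, \cite{La,LF} identify the limit points of closed-loop equilibria as weak equilibria, with no rate. We borrow from these two papers the principle that, on average, a single player has little influence on the population.

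\paragraph{Remark 2.3.} The proof uses $\kk>0$ and the infinite-dimensional nature of the noise, and the constants deteriorate as $\vv\to0$. We do not claim that $U$ is a classical solution of the master equation. On $\R^d$, {\bf (H)} asks the data to decay in $x$. The theorem and its proof hold on the torus as well, with Fourier series in place of integrals, and there {\bf (H)} imposes no decay.

\section{Proof of Theorem \ref{T}}

For a parameter $\lambda\ge1$ we equip $\HH^r$ with the equivalent norm
$$\|z\|_r^2=\int(\lambda^2+|k|^2)^r|\hat z(k)|^2\d k.$$
We write $\|\cdot\|=\|\cdot\|_{s+1}$ and $(\cdot,\cdot)$ for its inner product, which extends to $\HH^{s+2}\times\HH^s$. For a sequence $v=(v^n)$ in $\HH^{s+1}$ and $h\in\K$, let
$$\|v\|^2=\sum_n\|v^n\|^2,\qquad v\cdot h=\sum_nh^nv^n,\qquad \B v=\sum_n\<\si_n,\nn v^n\>.$$
Thus $\|v\cdot h\|\le\|v\|\,\|h\|_\K$.

\begin{lem}\label{KEY}
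If $\lambda$ is large enough, then $\|\B v\|_s^2\le(q+\kk)\|v\|^2$ for all $v$.
\end{lem}

\begin{proof}
Let $w(k)=\vv^2(1+|k|^2)^{-s}$ and $\omega(k)=(\lambda^2+|k|^2)^{-s}$, so that $\int w=q$. We first show that for large $\lambda$,
\begin{equation}\label{conv}
(\omega*w)(k)\le(q+\kk)\,\omega(k),\quad k\in\R^d.
\end{equation}
Let $\eta\in(0,1)$. If $|k-m|\le\eta(\lambda^2+|k|^2)^{1/2}$, then $\omega(m)\le(1-\eta)^{-2s}\omega(k)$. Otherwise $w(k-m)\le\vv^2\eta^{-2s}\omega(k)$. Hence
$$(\omega*w)(k)\le\Big\{(1-\eta)^{-2s}q+\vv^2\eta^{-2s}\int\omega\Big\}\omega(k).$$
Since $\int\omega\to0$ as $\lambda\to\infty$, \eqref{conv} follows by taking $\eta$ small and then $\lambda$ large.

We may assume that only finitely many $v^n$ are nonzero. Put $\Theta(m,l)=\sum_n\hat v^n(m)\hat\si_n(l)$. The $\hat\si_n$ are orthonormal in $L^2(w^{-1}\d l)$, so
$$\int\frac{|\Theta(m,l)|^2}{w(l)}\d l=\sum_n|\hat v^n(m)|^2 .$$
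We have $\widehat{\B v}(k)=\int{\rm i}\,m\cdot\Theta(m,k-m)\d m$. By the Cauchy--Schwarz inequality,
$$|\widehat{\B v}(k)|^2\le(\omega*w)(k)\int\frac{|m|^2}{\omega(m)}\,\frac{|\Theta(m,k-m)|^2}{w(k-m)}\d m.$$
Divide by $\omega(k)$, use \eqref{conv} and integrate in $k$. As $|m|^2/\omega(m)\le(\lambda^2+|m|^2)^{s+1}$, the lemma follows.
\end{proof}

Fix such a $\lambda$ and put $\bar\kk=\kk+\frac q2$. Then
\begin{align*}
2(z,\bar\kk\Delta z)&=-(q+2\kk)\|z\|_{s+2}^2+2\bar\kk\lambda^2\|z\|^2,\\
2(z,\B\zeta)&\le\Big(q+\frac{3\kk}2\Big)\|z\|_{s+2}^2+\frac{q+\kk}{q+3\kk/2}\|\zeta\|^2 .
\end{align*}
By Young's inequality, there is $c\in(0,1)$ such that for $\|h\|_\K\le K$,
\begin{equation}\label{COE}
2(z,\bar\kk\Delta z+\B\zeta+\zeta\cdot h+\Phi)\le(1-c)\|\zeta\|^2-c\|z\|_{s+2}^2+C\big(\|z\|^2+\|\Phi\|_s^2\big),
\end{equation}
where $C$ depends on $K$.

\subsection{Proof of Theorem \ref{T}(1)}

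Let $W$ be a Brownian motion for an arbitrary filtration $\G$ satisfying the usual conditions, and write $\E_t=\E(\cdot|\G_t)$. For a bounded progressive $h$ in $\K$, consider the backward equation
\begin{equation}\label{BS}
\d z_t=-\{\bar\kk\Delta z_t+\B\zeta_t+\zeta_t\cdot h_t+\Phi_t+\Psi_t\}\d t+\zeta_t\cdot\d W_t+\d M_t,\quad z_T=\xi,
\end{equation}
with $\Phi$ valued in $\HH^s$ and $\Psi$ in $\HH^{s+1}$. A solution consists of a c\`adl\`ag adapted $z$ in $\HH^{s+1}$, a progressive $\zeta$, and an $\HH^{s+1}$-valued martingale $M$ which starts from $0$ and is orthogonal to all $W^n$, such that
$$\E\Big[\sup_t\|z_t\|^2+\int_0^T\big(\|z_t\|_{s+2}^2+\|\zeta_t\|^2\big)\d t+[M]_T\Big]<\infty.$$
We call it \emph{bounded} if $\sup_t\|z_t\|\in L^\infty$. It\^o's formula for the squared norm in the triple $\HH^{s+2}\subset\HH^{s+1}\subset\HH^s$ (see \cite{GK}) and \eqref{COE} give
\begin{equation}\label{EN}
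\begin{split}
\d\|z_t\|^2\ge{}&\big\{c\|\zeta_t\|^2+c\|z_t\|_{s+2}^2-C\|z_t\|^2-C\|\Phi_t\|_s^2-2\|z_t\|\|\Psi_t\|\big\}\d t\\
&+\d[M]_t+\d N_t,
\end{split}
\end{equation}
where $N$ denotes a local martingale.

\begin{lem}\label{LIP}
Let $\xi$ be bounded in $\HH^{s+1}$ and $\Psi=0$. Let $\Phi_t=\Phi_t(z_t)$, where $\Phi_t(\cdot):\HH^{s+1}\to\HH^s$ is progressive, uniformly bounded and uniformly Lipschitz. Then \eqref{BS} has a unique solution. It is bounded, and
\begin{equation}\label{BMO}
\E_t\Big[\int_t^T\|\zeta_r\|^2\d r+[M]_T-[M]_t\Big]\le C,\quad t\in[0,T],
\end{equation}
where $C$ depends only on the bounds of $\xi,\Phi,h$.
\end{lem}

\begin{proof}
Given $(\bar z,\bar\zeta)$ in $L^2(\d t\otimes\P)$, solve the backward heat equation with source $\B\bar\zeta+\bar\zeta\cdot h+\Phi(\bar z)\in L^2(\d t\otimes\P;\HH^s)$. For data with bounded Fourier support, $\Delta$ is a bounded operator, and the solution is given by conditional expectation and the Kunita--Watanabe decomposition. General data follow by approximation, using It\^o's formula for $\|z\|^2$. Call the result $(z,\zeta)$.

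By \eqref{COE}, the differences of two inputs and of their outputs, denoted by the same letters, satisfy
$$\E\int_0^T\e^{\beta t}\big\{(\beta-C)\|z_t\|^2+\|\zeta_t\|^2\big\}\d t\le\E\int_0^T\e^{\beta t}\big\{C\|\bar z_t\|^2+(1-c)\|\bar\zeta_t\|^2\big\}\d t .$$
So the map is a contraction for large $\beta$. The bounds follow by applying \eqref{EN} to $\e^{Ct}\|z_t\|^2$ and taking $\E_t$.
\end{proof}

We shall use two facts about a bounded solution with $\Psi=0$ and $\Phi$ bounded.

\emph{Change of measure.} For a bounded progressive $h'$ in $\K$, let
$$\d\P'=\exp\Big[\int_0^T\<h'_t,\d W_t\>-\frac12\int_0^T\|h'_t\|_\K^2\d t\Big]\d\P,\qquad W'=W-\int_0^\cdot h'_t\d t .$$
The density and its inverse have all moments. Under $\P'$, $M$ is a local martingale orthogonal to $W'$, and \eqref{BS} holds with $(W',h-h')$ in place of $(W,h)$. The required integrability under $\P'$ follows from \eqref{EN} by localization, because $z$ is bounded.

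\emph{It\^o--Wentzell formula.} Let $h=0$. Let $X$ solve \eqref{X} in a filtration containing $\G$, in which $\G$-martingales remain martingales and $(B,W)$ is a Brownian motion. Write $\d[M,B]_t=\zeta^B_t\d t$. Since $s>\frac d2+2$, $\delta_{X_t}$ is a continuous semimartingale in the dual of $\HH^s$. The product rule gives
\begin{equation}\label{IW}
\d z_t(X_t)=\big\{\<\alpha_t,\nn z_t\>-\Phi_t+\sqrt{2\kk}\,{\rm div}\,\zeta^B_t\big\}(X_t)\d t+\d N_t,
\end{equation}
with $\d[N,B]_t=(\sqrt{2\kk}\,\nn z_t+\zeta^B_t)(X_t)\d t$. If $B$ is independent of $\G_T$, then $\zeta^B=0$. If $\E\int_0^T|\alpha_t|\d t<\infty$, then $N$ is a martingale, since $z_t(X_t)$ is bounded and the drift is integrable.

An \emph{environment} is a progressive process $m$ in $\PP_2$. Consider
\begin{equation}\label{HJ}
\begin{split}
&\d u_t=-\{\bar\kk\Delta u_t+\B v_t+v_t\cdot h_t-\bH_t(u_t,m_t)\}\d t+v_t\cdot\d W_t+\d M_t,\\
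&u_T=g(m_T).
\end{split}
\end{equation}
For $h=0$ this is the stochastic Hamilton--Jacobi--Bellman equation of Peng \cite{P}.

\begin{prp}\label{APR}
Equation \eqref{HJ} has a unique bounded solution, and $\|u_t\|\le R_0$ for a constant $R_0$ independent of $m$, $h$ and the filtration.
\end{prp}

\begin{proof}
For $R>0$, replace $\bH_t(u_t,m_t)$ by $\bH_t(\chi_tu_t,m_t)$, where $\chi_t=1\wedge(R/\|u_t\|)$. Lemma \ref{LIP} gives a unique solution of the modified equation, and it is bounded. It suffices to bound it by some $R_0$ independent of $R,m,h$. Indeed, $R=R_0$ then gives existence, and large $R$ gives uniqueness. By a change of measure we may assume $h=0$.

The Hamiltonian $H^\chi_r(x,p):=H_r(x,\chi_rp,m_r)$ is convex in $p$, and $|\nn_xH^\chi|\le K(1+|p|)$. Let $\ell(r)={\rm ess\,sup}\,\|\nn u_r\|_\infty$, which is a bounded function. Enlarge the space by an independent $B$, and fix $t,x,y$. Let $Y$ solve \eqref{X} from $Y_t=y$ with the bounded Lipschitz feedback
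$$\alpha_r=-\pp_pH^\chi_r(Y_r,\nn u_r(Y_r)).$$
Let $X$ solve \eqref{X} from $X_t=x$ with the same process $\alpha$. Then $\d(X-Y)=\{\si(X)-\si(Y)\}\d W$, so $\E_t|X_r-Y_r|\le C|x-y|$.

Put $p=\nn u_r(X_r)$ and $p'=\nn u_r(Y_r)$. By \eqref{IW} and convexity, the drift of $u_r(X_r)-u_r(Y_r)$ is
\begin{align*}
H^\chi_r(X_r,p)-H^\chi_r(Y_r,p')+\<\alpha_r,p-p'\>&\ge H^\chi_r(X_r,p)-H^\chi_r(Y_r,p)\\
&\ge-K(1+\ell(r))|X_r-Y_r|.
\end{align*}
Since $\nn_xg$ is bounded, it follows that
$$u_t(x)-u_t(y)\le C|x-y|\Big(1+\int_t^T\ell(r)\d r\Big).$$
By Gronwall's lemma, $\ell$ is bounded independently of $R,m,h$. Now \eqref{tame} gives $\|\bH_t(\chi_tu_t,m_t)\|_s\le C(1+\|u_t\|)$, and \eqref{EN} yields $\|u_t\|\le R_0$.
\end{proof}

Let $R_1$ be the supremum of $\|\bA_t(u,\mu)\|_\K$ over $\|u\|\le R_0$ and all $t,\mu$. The \emph{decoupled equation} in the environment $m$ is \eqref{HJ} with the choice
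\begin{equation}\label{DEC}
h_t=A_t:=\bA_t(u_t,m_t).
\end{equation}

\begin{prp}\label{FIX}
The decoupled equation has a unique bounded solution. It satisfies $\|u_t\|\le R_0$ and $\|A_t\|_\K\le R_1$, and \eqref{BMO} holds for $(v,M)$ with a constant independent of $m$ and the filtration.
\end{prp}

\begin{proof}
On the set of progressive $h$ with $\|h_t\|_\K\le R_1$, consider the map $h\mapsto\bA(u^h,m)$, where $(u^h,v^h,M^h)$ solves \eqref{HJ}. By Proposition \ref{APR}, it maps this set to itself, and its fixed points correspond to the bounded solutions of the decoupled equation. Lemma \ref{LIP} gives \eqref{BMO} for $(v^h,M^h)$, uniformly in $h$.

For $h,h'$ in this set, $z=u^h-u^{h'}$ solves \eqref{BS} with
$$\xi=0,\qquad\|\Phi_t\|_s\le C\|z_t\|,\qquad\Psi_t=v^{h'}_t\cdot(h_t-h'_t).$$
Let $n(t)={\rm ess\,sup}\|z_t\|$ and $a(t)={\rm ess\,sup}\|h_t-h_t'\|_\K$. By \eqref{EN} and \eqref{BMO},
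$$\|z_t\|^2\le C\,\E_t\int_t^Tn(r)a(r)\|v^{h'}_r\|\d r\le C\Big(\int_t^Tn(r)^2a(r)^2\d r\Big)^{\frac12}.$$
Thus $n(t)^4\le C\int_t^T(n^4+a^4)\d r$, and Gronwall's lemma gives $n(t)^4\le C\int_t^Ta^4\d r$. Since $\bA$ is Lipschitz in $u$, some iterate of the map is a contraction in the uniform norm.
\end{proof}

Next we introduce the population flow without drift. Let $\tW$ and $B$ be independent Brownian motions under a probability $\tP$. Let $X^y_{t,r}$ solve
\begin{equation}\label{FREE}
\d X_r=\sqrt{2\kk}\,\d B_r+\si(X_r)\d\tW_r,\quad r\in[t,T],\qquad X_t=y.
\end{equation}
With $\E^1$ the conditional expectation given $\tW$, define
$$m^{t,\mu}_r(f)=\int\E^1f(X^y_{t,r})\,\mu(\d y),\qquad m^\mu=m^{0,\mu}.$$
This is a continuous environment, and it is a fixed functional of $\tW$.

\begin{proof}[Proof of Theorem $\ref{T}(1)$]
(a) \emph{Best response.} Take any set-up as in Definition \ref{D1}(a) and any environment $(\mu_t)$. Let $u$ solve \eqref{HJ} with $h=0$ and $m_t=\mu_t$. By \eqref{IW}, every admissible control satisfies
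\begin{equation}\label{VER}
J(\alpha)=\E u_0(X_0)+\E\int_0^T\Gamma_t(X_t,\alpha_t,\nn u_t(X_t),\mu_t)\d t,
\end{equation}
where
$$\Gamma_t(x,a,p,\mu):=L_t(x,a,\mu)+\<a,p\>+H_t(x,p,\mu).$$
By Fenchel's inequality, $\Gamma\ge0$, with equality exactly when $a=-\pp_pH_t(x,p,\mu)$. The field $A_t=\bA_t(u_t,\mu_t)$ is bounded in $\K$, hence bounded and Lipschitz in $x$, so the feedback $\alpha_t=A_t(X_t)$ is admissible. It is therefore the unique minimizer of $J$.

(b) \emph{Existence.} Take independent $X_0,B,\tW$ under $\tP$, with $X_0$ of law $\mu$. Let $\G$ be generated by $\tW$, and $\F$ by all three. Let $X$ solve \eqref{FREE} from $X_0$, and put $\mu_t=m^\mu_t$. Solve the decoupled equation driven by $\tW$ in the environment $m^\mu$, and set
\begin{equation}\label{PW}
\d\P=\exp\Big[\int_0^T\<A_t,\d\tW_t\>-\frac12\int_0^T\|A_t\|_\K^2\d t\Big]\d\tP,\qquad W=\tW-\int_0^\cdot A_t\d t .
\end{equation}
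The density is $\G_T$-measurable. So under $\P$, the pair $(X_0,B)$ keeps its law and its independence of $\G_T$, and $\mu_t=\L(X_t|\G_T)$ still holds. Since $\sum_nA^n_t\si_n=A_t$, the process $X$ solves \eqref{X} with $\alpha_t=A_t(X_t)$. Under $\P$, $u$ solves \eqref{HJ} with $h=0$. By (a), $\alpha$ is optimal, and we have an equilibrium.

(c) \emph{Uniqueness.} Take any equilibrium, and let $u,A$ be as in (a), so that $\alpha_t=A_t(X_t)$. Make the change of measure with $h'=-A$, and call the result $(\tP,\tW)$. Then $X$ solves \eqref{FREE}. As in (b), $(X_0,B)$ remains independent of $\G_T$, and conditional laws given $\G_T$ are unchanged. Hence $\mu_t=m^\mu_t$.

It follows that $u$ is a bounded solution of the decoupled equation driven by $\tW$ in the environment $m^\mu$ and the filtration $\G$. The solution constructed in the filtration of $\tW$ is another one. By Proposition \ref{FIX} they coincide, so $A$ is the same functional of $\tW$ as in (b). Since $(\P,W)$ is recovered from $(\tP,\tW)$ by \eqref{PW}, the law of $(X,B,W,(\mu_t))$ is the one obtained in (b).
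\end{proof}

\subsection{Proof of Theorem \ref{T}(2)}

For a solution of \eqref{BS}, put $z^*=\sup_t\|z_t\|$ and
$$\mathcal N(z,\zeta)=z^*+\Big(\int_0^T\big(\|\zeta_t\|^2+\|z_t\|_{s+2}^2\big)\d t\Big)^{\frac12}.$$

\begin{lem}\label{STA}
Let $v$ satisfy $\E_t\int_t^T\|v_r\|^2\d r\le K$ for all $t$. Let $(z,\zeta,M)$ solve \eqref{BS}, with $z^*\in\bigcap_{p<\infty}L^p$, $\|h_t\|_\K\le K$, and
$$\|\Phi_t\|_s\le K\|z_t\|+a_t,\qquad\|\Psi_t\|\le K\|v_t\|\|z_t\|+a_t'$$
for nonnegative processes $a,a'$. Put $D=\|\xi\|+(\int_0^Ta_t^2\d t)^{1/2}+\int_0^Ta_t'\d t$. Then
$$\|\mathcal N(z,\zeta)\|_{L^p}\le C_p\|D\|_{L^{2p}},\quad p\ge4 .$$
\end{lem}

\begin{proof}
We use two facts from \cite[Ch.~VI]{DM} on a continuous adapted increasing process $I$ with $I_0=0$. If $\E_t(I_T-I_t)\le K$ for all $t$, then $\E\e^{I_T/(2K)}\le2$. If $\E_t(I_T-I_t)\le\E_tY$ for all $t$, then $\|I_T\|_{L^p}\le p\|Y\|_{L^p}$ for $p\ge1$ (Garsia's lemma).

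By the first fact, $\Lambda_t:=\exp\int_0^t(C+2K\|v_r\|)\d r$ has all moments, with bounds depending only on $C,K,T$. Apply \eqref{EN} to $\Lambda_t\|z_t\|^2$, with $C$ large, and localize. This gives
$$\|z_t\|^2+c\,\E_t\int_t^T\big(\|\zeta_r\|^2+\|z_r\|_{s+2}^2\big)\d r\le\E_tY,\qquad Y:=C\Lambda_T(D^2+z^*D).$$
By Doob's inequality, Garsia's lemma and H\"older's inequality,
$$\|\mathcal N(z,\zeta)\|_{L^p}^2\le C\|Y\|_{L^{p/2}}\le C\|D\|_{L^{2p}}^2+C\|z^*\|_{L^p}\|D\|_{L^{2p}} .$$
The last term is absorbed by Young's inequality.
\end{proof}

Assume {\bf (L)}. Let $(u,v,A)$ and $(u',v',A')$ solve the decoupled equation in environments $m$ and $m'$. Then $z=u'-u$ and $\zeta=v'-v$ solve \eqref{BS} with
\begin{equation}\label{DIF}
\begin{split}
&h=A',\qquad\Phi=\bH(u,m)-\bH(u',m'),\\
&\Psi=v\cdot(A'-A),\qquad\xi=g(m'_T)-g(m_T).
\end{split}
\end{equation}
Lemma \ref{STA} applies with $a_t=C(1\wedge\W_1(m_t,m'_t))$ and $a'_t=\|v_t\|a_t$. As $\int_0^T\|v_t\|^2\d t$ has all moments, we obtain
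\begin{equation}\label{ENV}
\|\mathcal N(u'-u,v'-v)\|_{L^p}\le C_p\sup_t\|1\wedge\W_1(m_t,m'_t)\|_{L^{4p}},\quad p\ge4 .
\end{equation}
The same holds on any interval $[t,T]$.

Since $\si\in C_b^2$, the flow \eqref{FREE} and its Jacobian $\mathcal J^y_{t,r}=\nn_yX^y_{t,r}$ satisfy the standard estimates
\begin{equation}\label{FLOW}
\|\mathcal J^y_{t,r}\|_{L^p}\le C_p,\qquad\|X^y_{t,r}-X^{y'}_{t,r}\|_{L^p}+\|\mathcal J^y_{t,r}-\mathcal J^{y'}_{t,r}\|_{L^p}\le C_p|y-y'|.
\end{equation}
Integrating against an optimal coupling and using Minkowski's inequality, we get
\begin{equation}\label{WAS}
\|\W_1(m^{t,\mu}_r,m^{t,\nu}_r)\|_{L^p}\le C_p\W_1(\mu,\nu).
\end{equation}

\begin{proof}[Proof of Theorem $\ref{T}(2)$]
Solve the decoupled equation on $[t,T]$ in the environment $m^{t,\mu}$ and the filtration of the increments of $\tW$ after $t$. Let $U_t(\mu)$ be the value of the solution at time $t$, which is deterministic. It is bounded by $R_0$, and it is Lipschitz in $\mu$ by \eqref{ENV} and \eqref{WAS}.

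If $\nu$ is a $\G_t$-measurable random measure, the solution in the environment $m^{t,\nu}$ equals $U_t(\nu)$ at time $t$. For countably valued $\nu$ this follows from uniqueness, and in general by approximation, using \eqref{ENV} and \eqref{WAS}. By the flow property, the solution in the environment $m^{t,\mu}$ thus satisfies $u_r=U_r(m^{t,\mu}_r)$ for $r\ge t$. In particular $U$ is right continuous in time, hence measurable.

By step (c) above, every equilibrium has $u_t=U_t(\mu_t)$ and $A_t=b_t(\cdot,\mu_t)$. This gives \eqref{DD}, and \eqref{VER} gives the minimal cost. The drift $b$ is bounded and Lipschitz in $(x,\mu)$. Picard iteration therefore yields a solution $X'$ of \eqref{DD} adapted to $(X_0,B,W)$, with $\mu'_t=\L(X'_t|W)$. As $(X_0,B)$ is independent of $\G_T$, we also have $\mu'_t=\L(X'_t|\G_T)$. Hence $\E\W_1(\mu_t,\mu_t')^2\le\E|X_t-X_t'|^2$, and Gronwall's lemma gives $X=X'$.
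\end{proof}

\subsection{Proof of Theorem \ref{T}(3)}

We work on the space of step (b) above, and drop the initial time $0$ from the notation. Write $|\phi|_\mu=\|\phi\|_{L^2(\mu)}$. The symbol $O(a)$ denotes a random quantity whose $L^p$ norms are at most $C_pa$ for all $p<\infty$, uniformly in time. By H\"older's inequality it has the same meaning under $\P$ and $\tP$.

Let $(m,u,v,A)$ correspond to $\mu$, and $(m^\phi,u^\phi,v^\phi,A^\phi)$ to $\mu\circ({\rm Id}+\phi)^{-1}$. Put $V_t=\mathcal J_t^{X_0}\phi(X_0)$. By \eqref{PW}, this is the process $V$ of the theorem.

\medskip
(a) \emph{Differentiability of the feedback.} By \eqref{ENV} and \eqref{WAS},
\begin{equation}\label{O1}
\W_1(m^\phi_t,m_t)+\mathcal N(u^\phi-u,v^\phi-v)+\|A^\phi_t-A_t\|_\K=O(|\phi|_\mu).
\end{equation}
For $G\in\{\bH_t,\bA_t,g\}$ define
$$\dot G[z]=G_u(u_t,m_t)z+\E^1\big[D^LG(u_t,m_t)(X_t)V_t\big],$$
with $t=T$ and $G_u=0$ when $G=g$. By \eqref{FLOW},
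$$X_t^{y+\phi(y)}-X_t^y=\mathcal J^y_t\phi(y)+O(|\phi(y)|^2).$$
We apply Taylor's formula to $G_\mu$ and integrate in $y$ by Minkowski's inequality. Together with {\bf (C)} and \eqref{O1}, this gives
\begin{equation}\label{O2}
G(u^\phi_t,m^\phi_t)-G(u_t,m_t)=\dot G[u^\phi_t-u_t]+O(|\phi|_\mu^2).
\end{equation}
Consider the linear equation
\begin{equation}\label{LIN}
\begin{split}
&\d z_t=-\big\{\bar\kk\Delta z_t+\B\zeta_t+\zeta_t\cdot A_t+v_t\cdot\dot A_t-\dot\bH_t[z_t]\big\}\d t+\zeta_t\cdot\d\tW_t,\\
&z_T=\dot g,\qquad\dot A_t:=\dot\bA_t[z_t].
\end{split}
\end{equation}
By \eqref{DIF} and \eqref{O2}, the pair $(u^\phi-u,v^\phi-v)$ solves \eqref{LIN} up to three errors:
\begin{itemize}
\item an error $O(|\phi|_\mu^2)$ in the terminal value;
\item a source $O(|\phi|_\mu^2)$ in $\HH^s$;
\item a source $v\cdot O(|\phi|_\mu^2)+(v^\phi-v)\cdot(A^\phi-A)$ in $\HH^{s+1}$.
\end{itemize}
By \eqref{O1}, their total size $D$ in the sense of Lemma \ref{STA} is $O(|\phi|_\mu^2)$. So for $\theta\in(0,1]$, the pair $\theta^{-1}(u^{\theta\phi}-u,v^{\theta\phi}-v)$ solves \eqref{LIN} with errors of size $O(\theta|\phi|_\mu^2)$.

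Apply Lemma \ref{STA} to the difference of two such pairs. They converge as $\theta\downarrow0$ to a solution $(z,\zeta)$ of \eqref{LIN}, and
\begin{equation}\label{O3}
z^*=O(|\phi|_\mu),\qquad\|u^\phi_t-u_t-z_t\|+\|A^\phi_t-A_t-\dot A_t\|_\K=O(|\phi|_\mu^2).
\end{equation}
By the same lemma, the solution is unique among those for which $z^*$ has all moments, so it is linear in $\phi$. Thus $U_0$ is $L$-differentiable, with $D^L_\phi U_0(\mu)=z_0$. The same argument applies to $U_t$.

\medskip
(b) \emph{Integration by parts in $B$.} Let $0<\tau\le t$, $e\in\R^d$, and
$$M^{y,e}_\tau=\frac1{\tau\sqrt{2\kk}}\int_0^\tau\<\mathcal J_r^ye,\d B_r\>.$$
We follow Bismut's argument \cite{Bi}, perturbing $B$ only. The Malliavin derivative of $X_r^y$ along the shift $(\tau\sqrt{2\kk})^{-1}\int_0^{\cdot\wedge\tau}\mathcal J^y_{r'}e\,\d r'$ equals $\tau^{-1}(r\wedge\tau)\mathcal J_r^ye$, since both solve the same linear SDE. Integration by parts gives, for $f\in C_b^1$,
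$$\nn_e\,\E^1f(X_t^y)=\E^1[f(X^y_t)M_\tau^{y,e}].$$
By a monotone class argument, for all bounded measurable $f$ the right-hand side is independent of $\tau$, and
\begin{equation}\label{INT}
\E^1f(X_t^{y+e})-\E^1f(X_t^y)=\int_0^1\E^1\big[f(X_t^{y+\theta e})M_\tau^{y+\theta e,e}\big]\d\theta .
\end{equation}

Let $\|f\|_\infty\le1$. By \eqref{INT}, the map $y\mapsto\E^1f(X_t^y)$ is Lipschitz in $L^p(\tP)$ with constant $C_pt^{-1/2}$. The same is true of the random field $\Pi(y):=\E^1f(X^y_{t/2,t})$, which is independent of the noises up to time $t/2$. We have
$$\E^1[f(X_t^y)M^{y,e}_{t/2}]=\E^1[\Pi(X^y_{t/2})M^{y,e}_{t/2}].$$
By \eqref{FLOW} and H\"older's inequality, this is Lipschitz in $y$ in $L^p(\tP)$ with constant $C_p|e|/t$. Take $e=\phi(y)$ in \eqref{INT} and integrate against $\mu$. With $M^\phi=(t\sqrt{2\kk})^{-1}\int_0^t\<V_r,\d B_r\>$, we obtain
\begin{equation}\label{O4}
m^\phi_t(f)-m_t(f)=O(t^{-1/2}|\phi|_\mu),\qquad m^\phi_t(f)-m_t(f)=\E^1[f(X_t)M^\phi]+O(t^{-1}|\phi|_\mu^2).
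\end{equation}

\medskip
(c) \emph{The formula.} Comparing the densities \eqref{PW} for the two initial distributions, we find
$$P_tf(\mu\circ({\rm Id}+\phi)^{-1})=\E[\mathcal R_t\,m_t^\phi(f)],$$
where $\E$ refers to the equilibrium measure $\P$ for $\mu$, and
$$\mathcal R_0=1,\qquad\d\mathcal R_r=\mathcal R_r\<A^\phi_r-A_r,\d W_r\>.$$
Since $A^\phi-A$ is bounded, $\mathcal R_r=O(1)$. By \eqref{O1}, \eqref{O3} and the BDG inequality,
$$\mathcal R_t-1=O(|\phi|_\mu),\qquad\mathcal R_t-1=\int_0^t\<\dot A_r,\d W_r\>+O(|\phi|_\mu^2).$$
Combining this with \eqref{O4}, we get
\begin{align*}
&P_tf(\mu\circ({\rm Id}+\phi)^{-1})-P_tf(\mu)\\
&\qquad=\E\Big[\E^1[f(X_t)M^\phi]+m_t(f)\int_0^t\<\dot A_r,\d W_r\>\Big]+O(t^{-1}|\phi|_\mu^2).
\end{align*}
The operator $\E^1$ is the conditional expectation given $\G_T$ under $\P$ as well, and $m_t(f)=\E^1f(X_t)$. So the main term is the right-hand side of \eqref{BIS}. The weight in \eqref{BIS} is linear in $\phi$, has mean zero, and has $L^2$ norm at most $Ct^{-1/2}|\phi|_\mu$. This proves the $L$-differentiability of $P_tf$, together with \eqref{BIS} and \eqref{GR}. \qed

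\subsection{Proof of Theorem \ref{T}(4)}

Let $\rho_0=\sup\{\|h\|_\infty:\|h\|_\K\le R_1\}$. Fix a $\delta$-Nash equilibrium and write $\P=\P^{\boldsymbol\alpha}$. We call a quantity \emph{small} if it is at most $C(\delta+N^{-1})^\gamma$ for some $\gamma>0$ depending only on $d$.

\medskip
(a) \emph{On average, the players use a common feedback.} Take for $\G$ the full filtration of the game. Solve \eqref{HJ} under $\P$ with $h=0$ in the environment $m^N$, and put $A_t=\bA_t(u_t,m^N_t)$. Write $\d[M,B^i]_t=\zeta^i_t\d t$, and let $e_i=(\E\int_0^T\|\zeta^i_t\|^2\d t)^{1/2}$. Since the $B^i$ are independent, \eqref{BMO} gives
$$\sum_ie_i^2\le\E[M]_T\le C,\qquad\text{so that}\quad\frac1N\sum_ie_i\le\frac C{\sqrt N}.$$

For $|a|\le\rho$ and $p$ in a bounded set, we have
$$\Gamma_t(x,a,p,\mu)\ge c'|a+\pp_pH_t(x,p,\mu)|^2$$
for some $c'>0$. To see this, test the supremum defining $L$ at $p-\tau(a+\pp_pH)$ with small $\tau>0$, and use the local bound on $\pp_p^2H$. Hence \eqref{IW} gives
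$$J^i(\boldsymbol\alpha)\ge\E u_0(X_0^i)+c'\,\E\int_0^T|\alpha^i_t-A_t(X^i_t)|^2\d t-Ce_i .$$

Let player $i$ deviate to the strategy $\beta_t=A_t(X^i_t)$. The processes $X^j,m^N,u$ do not change; only the measure does. The new measure $\P'$ agrees with $\P$ on $\G_0$, and is the Girsanov transform in $B^i$ with the bounded kernel $(2\kk)^{-1/2}(\beta-\alpha^i)$. By \eqref{IW} and the formula for $[N,B]$ after it, the drift of $u_t(X^i_t)$ under $\P'$ is
$$\Big\{\bH_t(u_t,m^N_t)+\<\beta_t,\nn u_t\>+\sqrt{2\kk}\,{\rm div}\,\zeta^i_t+\frac{\<\zeta^i_t,\beta_t-\alpha^i_t\>}{\sqrt{2\kk}}\Big\}(X^i_t).$$
Now $\Gamma$ vanishes along $\beta$, and $\d\P'/\d\P$ is bounded in $L^2(\P)$ uniformly in $i$ and $N$. Therefore
$$J^i(\beta,\boldsymbol\alpha^{-i})\le\E u_0(X^i_0)+Ce_i.$$
The Nash property then yields
\begin{equation}\label{AVG}
\frac1N\sum_i\E\int_0^T|\alpha^i_t-A_t(X^i_t)|^2\d t\le C(\delta+N^{-1/2}).
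\end{equation}

\medskip
(b) \emph{The common feedback is close to $b$.} Make the change of measure with $h'=-A$, and call the result $(\tP,\tW)$. For $0\le\xi\le1$ we have $\tilde\E\xi\le C(\E\xi)^{1/2}$, and conversely. So for bounded nonnegative variables, smallness of the mean is the same under both measures.

Let $Y^i$ solve \eqref{FREE} with $(B^i,\tW)$ from $X_0^i$. Under $\tP$, given $\tW$, the $Y^i_t$ are i.i.d.\ with law $m^\mu_t$. By \cite[Theorem 1]{FG}, the empirical measure $\nu^N$ of $N$ independent samples from $\nu\in\PP_2$ satisfies
\begin{equation}\label{FG}
\E\W_1(\nu^N,\nu)\le C\nu(|\cdot|^2)^{1/2}N^{-1/(d+3)}.
\end{equation}
Under $\P$, the process $Y^i$ solves \eqref{X} with the Lipschitz feedback $A_t(Y_t^i)$. So \eqref{AVG} and Gronwall's lemma show that $\frac1N\sum_i\E\sup_t|X^i_t-Y^i_t|^2$ is small. Together with \eqref{FG}, this shows that $\sup_t\E[1\wedge\W_1(m^N_t,m^\mu_t)]$ is small.

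Under $\tP$, $u$ solves the decoupled equation in the environment $m^N$, while $U_t(m^\mu_t)$ solves it in the environment $m^\mu$. By \eqref{ENV}, $\sup_t\E\|u_t-U_t(m^\mu_t)\|^2$ is small. By {\bf (L)} and the Lipschitz continuity of $U$,
$$\|A_t-b_t(\cdot,m^N_t)\|_\infty\le C\|u_t-U_t(m^\mu_t)\|+C\big(1\wedge\W_1(m^N_t,m^\mu_t)\big).$$
Combining this with \eqref{AVG}, we arrive at
$$\d X^i_t=\{b_t(X^i_t,m^N_t)+\epsilon^i_t\}\d t+\sqrt{2\kk}\,\d B^i_t+\si(X^i_t)\d W_t,$$
where $\frac1N\sum_i\E\int_0^T|\epsilon^i_t|^2\d t$ is small.

\medskip
(c) \emph{Synchronous coupling.} Given $W$, the $X^{*,i}_t$ are i.i.d.\ with the equilibrium law $\mu_t$. Let $m^{*,N}_t$ be their empirical measure. Since $b$ is bounded and Lipschitz,
\begin{align*}
|b_t(X^i_t,m^N_t)-b_t(X^{*,i}_t,\mu_t)|\le{}&C|X^i_t-X^{*,i}_t|+\frac CN\sum_j|X^j_t-X^{*,j}_t|\\
&+C\big(1\wedge\W_1(m^{*,N}_t,\mu_t)\big).
\end{align*}
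The last term has a small second moment by \eqref{FG}. The BDG inequality and Gronwall's lemma now show that $\frac1N\sum_i\E\sup_t|X^i_t-X^{*,i}_t|^2$ is small, which completes the proof. \qed

\begin{thebibliography}{99}\small

\bibitem{BF} M. Bardi, M. Fischer, On non-uniqueness and uniqueness of solutions in finite-horizon mean field games, \emph{ESAIM Control Optim. Calc. Var.} 25 (2019).

\bibitem{BCCD} E. Bayraktar, A. Cecchin, A. Cohen, F. Delarue, Finite state mean field games with Wright--Fisher common noise, \emph{J. Math. Pures Appl.} 147 (2021).

\bibitem{Bi} J.-M. Bismut, \emph{Large Deviations and the Malliavin Calculus}, Birkh\"auser, 1984.

\bibitem{CDLL} P. Cardaliaguet, F. Delarue, J.-M. Lasry, P.-L. Lions, \emph{The Master Equation and the Convergence Problem in Mean Field Games}, Princeton University Press, 2019.

\bibitem{CJ} P. Cardaliaguet, B. Jourdain, Regularization of a mean-field SDE by an additive common noise: the conditional expectation case, arXiv:2605.11785.

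\bibitem{CD} R. Carmona, F. Delarue, \emph{Probabilistic Theory of Mean Field Games with Applications I, II}, Springer, 2018.

\bibitem{CDL} R. Carmona, F. Delarue, D. Lacker, Mean field games with common noise, \emph{Ann. Probab.} 44 (2016).

\bibitem{D19} F. Delarue, Restoring uniqueness to mean-field games by randomizing the equilibria, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 7 (2019).

\bibitem{DH} F. Delarue, W. R. P. Hammersley, Rearranged stochastic heat equation, arXiv:2210.01239.

\bibitem{DO} F. Delarue, Y. Ouknine, Intrinsic regularization by noise for 1d mean field games, arXiv:2401.13844.

\bibitem{DM} C. Dellacherie, P.-A. Meyer, \emph{Probabilities and Potential B}, North-Holland, 1982.

\bibitem{FT} R. Foguen Tchuendom, Uniqueness for linear-quadratic mean field games with common noise, \emph{Dyn. Games Appl.} 8 (2018).

\bibitem{FG} N. Fournier, A. Guillin, On the rate of convergence in Wasserstein distance of the empirical measure, \emph{Probab. Theory Related Fields} 162 (2015).

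\bibitem{GMMZ} W. Gangbo, A. R. M\'esz\'aros, C. Mou, J. Zhang, Mean field games master equations with nonseparable Hamiltonians and displacement monotonicity, \emph{Ann. Probab.} 50 (2022).

\bibitem{GK} I. Gy\"ongy, N. V. Krylov, On stochastic equations with respect to semimartingales II. It\^o formula in Banach spaces, \emph{Stochastics} 6 (1982).

\bibitem{HMC} M. Huang, R. P. Malham\'e, P. E. Caines, Large population stochastic dynamic games: closed-loop McKean--Vlasov systems and the Nash certainty equivalence principle, \emph{Commun. Inf. Syst.} 6 (2006).

\bibitem{HSW} X. Huang, Y. Song, F.-Y. Wang, Bismut formula for intrinsic/Lions derivatives of distribution dependent SDEs with singular coefficients, \emph{Discrete Contin. Dyn. Syst.} 42 (2022).

\bibitem{La} D. Lacker, On the convergence of closed-loop Nash equilibria to the mean field game limit, \emph{Ann. Appl. Probab.} 30 (2020).

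\bibitem{LF} D. Lacker, L. Le Flem, Closed-loop convergence for mean field games with common noise, \emph{Ann. Appl. Probab.} 33 (2023).

\bibitem{LL} J.-M. Lasry, P.-L. Lions, Mean field games, \emph{Jpn. J. Math.} 2 (2007).

\bibitem{MR} X. Ma, P. Ren, Extrinsic derivatives for SDEs and SPDEs with distribution dependent noise, arXiv:2602.10672.

\bibitem{M} V. Marx, Infinite-dimensional regularization of McKean--Vlasov equation with a Wasserstein diffusion, arXiv:2002.10157.

\bibitem{P} S. Peng, Stochastic Hamilton--Jacobi--Bellman equations, \emph{SIAM J. Control Optim.} 30 (1992).

\bibitem{R26} P. Ren, Bismut formula for intrinsic derivative of DDSDEs with singular interactions, arXiv:2604.08899.

\bibitem{RW} P. Ren, F.-Y. Wang, Bismut formula for Lions derivative of distribution dependent SDEs and applications, \emph{J. Differential Equations} 267 (2019).

\bibitem{T} M. E. Taylor, \emph{Partial Differential Equations III: Nonlinear Equations}, Springer, 1996.

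\end{thebibliography}
\end{document}
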